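# Effectiveness of Simulated Annealing and Local Search for Geometric Optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Does local search need large neighborhoods to find near-optimal solutions in the plane? We prove that the smallest moves suffice once cost-increasing moves are accepted as in simulated annealing. With 2-exchanges alone, annealing finds a tour through $n$ random points within a factor $1+\varepsilon$ of optimal. It takes $O_\varepsilon(n^{5/2})$ steps from any initial tour, and $O_\varepsilon(n)$ steps with short moves from a space-filling-curve tour. Changing one facility at a time, annealing is a polynomial-time approximation scheme on worst-case inputs for uniform facility location. With a re-centering step, the same holds for $k$-median and $k$-means, with no extra centers. We also prove that the Steiner tree local search of Cohen-Addad and Mathieu is an approximation scheme on every input in the plane, which removes their randomness assumption.

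**Keywords:** Simulated Annealing, Local Search, PTAS, TSP, Steiner Tree, $k$-Median, $k$-Means

## 1 Introduction

**Local search and annealing.** There are two standard remedies for poor local optima. The first is to enlarge the neighborhood. Cohen-Addad and Mathieu [CM15] showed that exchanging $1/\varepsilon^{c}$ elements at a time gives approximation schemes for several problems in the plane. Such neighborhoods are far larger than those used in practice.

The second remedy keeps the moves small and sometimes accepts one that increases the cost. This is simulated annealing, which Kirkpatrick, Gelatt and Vecchi [KGV83] and Černý [Č85] demonstrated on the Euclidean traveling salesman problem. Its general convergence theory [Haj88] gives no polynomial time bound.

We address two questions raised by [CM15]. Does the second remedy achieve what the first does? And does local search for Steiner tree need random inputs, as it does for the traveling salesman problem?

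**Problems studied.** All inputs lie in the Euclidean plane. The *traveling salesman problem* (TSP) asks for a shortest tour through $n$ points. The *Steiner tree* problem asks for a set $S$ of extra points minimizing the length of a minimum spanning tree of $S$ and the terminals.

The clustering problems have a set $\mathcal C$ of clients, a set $F$ of candidate centers and an exponent $p\in\{1,2\}$. The service cost of $S\subseteq F$ is $\mathrm{serv}(S)=\sum_{c\in\mathcal C}d(c,S)^p$. *Uniform facility location* minimizes $f|S|+\mathrm{serv}(S)$. The *$k$-median* ($p=1$) and *$k$-means* ($p=2$) problems minimize $\mathrm{serv}(S)$ subject to $|S|=k$.

**Algorithms.** We use the textbook moves: reverse a part of the tour, open or close one facility, or swap one center. We make no assumption that the Markov chain mixes. Its free energy decreases and is bounded below, so in most steps it barely changes. In such a step the chain is close to equilibrium in every small part of the instance. Geometry then turns this local statement into a global one.

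**Results.**

1. For TSP on random points, annealing with 2-exchanges finds a tour of length $(1+\varepsilon)\mathrm{OPT}$ in $O_\varepsilon(n^{5/2})$ steps from any start. A short-range version needs only $O_\varepsilon(n)$ steps (Theorem 3.1). This is our main result. It follows from an additive guarantee for every point set (Theorem 3.2).
2. For Steiner tree, exchanging a constant number of Steiner points gives an approximation scheme on worst-case inputs (Theorem 3.5).
3. For uniform facility location, annealing with single openings and closings is a polynomial-time approximation scheme on worst-case inputs (Theorem 4.2).
4. For $k$-median and $k$-means, annealing with single swaps visits, in polynomial time, a solution whose partition of the clients is within $1+\varepsilon$ of optimal (Theorem 4.3).

**Related work.** **TSP and Steiner Tree.** Karp [Kar77] solved random instances nearly optimally by dissection. Arora [Aro98] gave an approximation scheme for all instances, and remarked that it resembles a local search that allows cost-increasing exchanges. Cohen-Addad and Mathieu [CM15] proved that exchanges of size $O(1/\varepsilon^2)$ suffice for TSP and Steiner tree on random inputs.

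For 2-exchanges on random inputs, the known guarantee is a constant factor [CKT99]. Experiments place plain 2-opt several percent above the optimum and show that annealing improves on it [JM97]. In the worst case, exchanges of any fixed size have ratio $\Theta(\log n/\log\log n)$ [BHZ23]. For Steiner tree on worst-case inputs, the local search guarantees we know of are constant factors (see, for example, [GMP20]).

**Facility Location and $k$-Median.** Single swaps give constant factors [AGK+04, KMN+04, GT08]. The $k$-median scheme of [CM15] uses $(1+\varepsilon)k$ centers. Cohen-Addad, Klein and Mathieu [CKM19] and Friggstad, Rezapour and Salavatipour [FRS19] removed the extra centers and covered $k$-means, with swaps whose size grows with $1/\varepsilon$. We reuse the Voronoi separator argument of [CKM19] and their idea of setting aside closely matched pairs of centers. Our additional task is to break each large swap into single swaps whose intermediate costs are affordable at one common temperature.

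**Other related work.** Annealing is known to approximate maximum matching [SH88] and minimum spanning tree [DRW24] in polynomial time. Both problems are in P. We know of no earlier proof that it comes within $1+\varepsilon$ of the optimum in polynomial time for any problem studied here.

The idea that small loss of free energy forces local equilibrium goes back to Holley [Hol71]. Liu, Mohanty, Raghavendra, Rajaraman and Wu [LMR+24] used it to analyze slowly mixing chains as algorithms. Lemma 2.1 is a version of this principle for cooling schedules.

**Plan.** Section 2 presents the algorithm and the probabilistic tools. Section 3 treats TSP and Steiner tree, and Section 4 treats clustering. Throughout, $\varepsilon$ is a power of two below a small absolute constant, and $O(\cdot)$ without a subscript hides absolute constants.

## 2 Polynomial-Time Annealing Algorithms

Let $\Omega$ be a finite set of solutions with a symmetric neighbor relation. Let $q>0$ be such that every solution has at most $1/(2q)$ neighbors. A *move* is an ordered pair of neighbors.

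> **Algorithm 1: Annealing**
>
> **Input:** a solution $X_0$ and temperatures $T_0\ge T_1\ge\dots>0$.
>
> For $t=0,1,\dots$:
> 1. Propose at most one neighbor $Y$ of $X_t$, each with probability $q$.
> 2. Accept $Y$ with probability $\min\{1,e^{(\mathrm{cost}(X_t)-\mathrm{cost}(Y))/T_t}\}$.
> 3. Set $X_{t+1}=Y$ if a proposal was accepted, and $X_{t+1}=X_t$ otherwise.
>
> **Output:** the cheapest solution visited.

The moves depend on the problem.

- **TSP.** Fix a *range* $R\in(0,\infty]$. A move is a 2-exchange whose two old and two new edges all have length at most $R$. The set $\Omega$ consists of the tours that have the same edges longer than $R$ as $X_0$. Let $m$ be the number of pairs of points at distance at most $2R$. With probability $1/2$, we draw one of these pairs and one of the two paths joining it in the tour, and propose reversing that path if this is a move. Every move arises from two paths, so $q=1/(2m)$. The case $R=\infty$ is the classical algorithm. A finite range is in the spirit of [BL84].
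- **Facility location.** Solutions are nonempty subsets of $F$. A move adds or deletes one center, and $q=1/(2|F|)$.
- **$k$-median and $k$-means.** A move replaces one center by another candidate, and $q=1/(2k|F|)$.

Let $\mu_t$ be the law of $X_t$, and let $\pi_t(x)\propto e^{-\mathrm{cost}(x)/T_t}$ be the Gibbs distribution. The *dissipation* of step $t$ is

$$\sigma_t=\mathrm{KL}(\mu_t\|\pi_t)-\mathrm{KL}(\mu_{t+1}\|\pi_t).$$

When a step is fixed we drop the index $t$. We then write $h=\sqrt{\mu/\pi}$ and, for a set $M$ of moves,

$$\mathcal E(M)=q\sum_{(x,y)\in M}\min\{\pi(x),\pi(y)\}\,(h(x)-h(y))^2 .$$

The next lemma is proved in Appendix A.

**Lemma 2.1.**

1. *We have $\sigma_t\ge0$ and $\sum_tT_t\sigma_t\le \mathrm{cost}(X_0)-\mathrm{OPT}+T_0\ln|\Omega|$. For $t'\ge t$, we have $\mathbb E\,\mathrm{cost}(X_{t'})\le\mathbb E\,\mathrm{cost}(X_t)+T_t\ln|\Omega|$.*
2. *For every set $M$ of moves, $\mathcal E(M)\le6\sigma$.*
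3. *Give each move a weight $w(x,y)\in[0,1]$, which is zero unless the gain $g(x,y)=\mathrm{cost}(x)-\mathrm{cost}(y)$ is positive. Then*
$$\mathbb E_{x\sim\mu}\sum_y w(x,y)g(x,y)\le 2T\Big(\frac\sigma q+\max_y\sum_x w(x,y)e^{-g(x,y)/2T}\Big).$$
4. *Suppose each $x\in A\subseteq\Omega$ is given a simple path of at most $s$ moves from $M$. The path starts at $x$, never exceeds cost $\mathrm{cost}(x)+B$, and ends at cost at most $\mathrm{cost}(x)-\gamma$. If every solution lies on at most $D$ of these paths, then*
$$\mu(A)\le 2De^{-\gamma/T}+2sDe^{B/T}\,\mathcal E(M)/q .$$

Call $x$ *$(s,\gamma,B)$-stable* if no path as in part 4 starts at $x$. The *halving schedule* halves the temperature after each phase of $N$ steps.

**Corollary 2.2.** *Let $n\ge4$ and $a,s,K\ge1$. Suppose that $q\ge1/(2n^2)$, $\ln|\Omega|\le n$, $\gamma\le T_0\le n^a\gamma$ and $\mathrm{cost}(X_0)-\mathrm{OPT}\le n^a\gamma$. For a suitable $N=n^{O(a+sK)}$, the halving schedule visits an $(s,\gamma,K\gamma)$-stable solution within $O(a\log n+\log s)$ phases, with probability at least $1-1/n$.*

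*Proof.* Some phase has $5s\ln n\le\gamma/T\le10s\ln n$. By part 1, one of its steps has $\sigma\le s\,n^{a+O(1)}/N$. Apply parts 4 and 2 at that step to the set of unstable solutions. At most $D=n^{3s}$ solutions lie within $s$ moves of a given one. So the probability of being unstable is at most $2n^{-2s}+n^{O(sK)}\sigma\le1/n$. ∎

## 3 Euclidean Traveling Salesman Problem and Steiner Tree

### 3.1 Traveling Salesman

We scale the square to have area $n$, so that the relevant temperatures are constants. The *curve tour* visits the points in the order of a space-filling curve [PB89]. That curve is Hölder continuous with exponent $1/2$, so the squared edge lengths of the tour sum to $O(n)$. Hence its length, and therefore $\mathrm{OPT}$, is $O(n)$.

**Theorem 3.1.** *For every $\varepsilon>0$ there are constants $\tau,\rho,C$ with the following property. Draw $n$ points independently and uniformly from $[0,\sqrt n]^2$, with $n$ large enough. Each statement below holds with probability at least $1-\varepsilon$.*

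- *Let $R=\infty$. Take any initial tour and any schedule that spends at least $Cn^{5/2}$ steps at temperatures in $[\tau/2,\tau]$. Then Algorithm 1 returns a tour of length at most $(1+\varepsilon)\mathrm{OPT}$.*
- *Let $R=\rho$. Start from the curve tour and keep the temperature at $\tau$. Then, for any given $t\ge Cn$, the tour $X_t$ has length at most $(1+\varepsilon)\mathrm{OPT}$.*

We derive this from a statement about arbitrary inputs.

**Theorem 3.2.** *Consider any $n\ge\varepsilon^{-4}$ points in $[0,\sqrt n]^2$. Let $R\ge2\varepsilon^{-2}$ and $0<\tau\le\varepsilon^{13}$, and let $\Lambda$ be the total length of the edges of $X_0$ longer than $R$. If $T_0,\dots,T_{N-1}\in[\tau/2,\tau]$, then*

$$\frac1N\sum_{t<N}\mathbb E\,\mathrm{cost}(X_t)\le\mathrm{OPT}+O(\varepsilon n+\Lambda)+C(\varepsilon,\tau)\,\frac{m\,(\mathrm{cost}(X_0)+\ln|\Omega|)}{N}.$$

*Proof of Theorem 3.1.* With probability tending to one, $\mathrm{OPT}=\Omega(n)$ [BHH59]. The excess of a tour over $\mathrm{OPT}$ is nonnegative. By Markov's inequality, and after replacing $\varepsilon$ by a small multiple of $\varepsilon^2$, it suffices to bound the expected excess by $O(\varepsilon n)$. Take $\tau=\varepsilon^{13}$ and $\rho=2\varepsilon^{-2}$, and condition on the points.

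For the first statement, restart the clock when the temperature enters $[\tau/2,\tau]$, and condition on the tour at that time. We have $\Lambda=0$, $m\le n^2$ and $\mathrm{cost}(X_0)+\ln|\Omega|=O(n^{3/2})$. Theorem 3.2 gives the bound.

For the second, $\mathbb E\,m=O(\rho^2n)$, so $m=O(\rho^2n/\varepsilon)$ except with probability $\varepsilon$. A tour is determined by the successor of each point. By concavity of the logarithm,

$$\ln|\Omega|\le n\ln(2+2m/n)=O(n\log(1/\varepsilon)).$$

The bound on squared lengths gives $\Lambda=O(n/\rho)$. By Theorem 3.2, some step before $Cn$ has expected excess $O(\varepsilon n)$. By Lemma 2.1(1), the expected excess at any later step is larger by at most $\tau\ln|\Omega|=O(\varepsilon n)$. ∎

We now prove Theorem 3.2. Fix a step, with temperature $T$, law $\mu$ and dissipation $\sigma$.

**Similar edges.** A 2-optimal tour cannot contain many nearly identical edges [CKT99]. We first show that the same holds on average under $\mu$.

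For each power of two $\ell\ge\varepsilon$, fix a grid with cells of side $\ell/8$. An edge of length in $[\ell,2\ell)$ and at most $R$ has *type* $\theta=(\ell,\{Q,Q'\})$, where $Q\neq Q'$ are the cells containing its ends. We call $\ell=\ell_\theta$ the *scale* of the type. Each cell occurs in $O(1)$ types of its scale. If a tour $x$ has $j$ edges of type $\theta$, put $z_\theta=\max\{j-2,0\}$. The *surplus* of $x$ is

$$Z(x)=\sum_\theta\ell_\theta z_\theta .$$

**Lemma 3.3.** $\mathbb E_\mu Z=O(m\sigma+\varepsilon n)$.

*Proof.* Orient the tour. Suppose edges $ab$ and $a'b'$ of type $\theta$ both run from $Q$ to $Q'$. Replacing them by $aa'$ and $bb'$ is a move of gain at least $\ell_\theta$. There are at least $z_\theta^2/4$ such pairs.

Let $n_\theta$ be the number of points in $Q\cup Q'$. Give these moves the weight

$$w_\theta=\min\{1,\;e^{\ell_\theta/4T}/n_\theta\},$$

and give all other moves weight zero.

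A given tour $y$ is the result of at most $n_\theta^2$ moves of type $\theta$. Indeed, such a move is determined by an edge of $y$ inside $Q$ and an edge of $y$ inside $Q'$. The numbers $n_\theta$ of one scale sum to $O(n)$. Lemma 2.1(3) therefore gives

$$\mathbb E_\mu\sum_\theta w_\theta\ell_\theta z_\theta^2\le 8T\Big(2m\sigma+O(n)\sum_\ell e^{-\ell/4T}\Big).$$

Next, $z_\theta\le w_\theta z_\theta^2+n_\theta e^{-\ell_\theta/4T}$. If $w_\theta=1$, this holds because $z_\theta$ is an integer. Otherwise it is the inequality $z\le wz^2+1/w$. Thus

$$\mathbb E_\mu Z\le16Tm\sigma+O(n)\sum_\ell(T+\ell)e^{-\ell/4T}.$$

The last sum runs over powers of two $\ell\ge\varepsilon$. It is $O(\varepsilon)$ because $T\le\varepsilon^{13}$. ∎

**Boxes.** Cut the plane into square boxes of side $\varepsilon^{-2}$ by a uniformly shifted grid, independent of the algorithm. There are $O(\varepsilon^4n)$ boxes meeting the input square, and their total perimeter is $O(\varepsilon^2n)$. A box is *crowded* if it contains more than $\beta=\varepsilon^{-6}$ points.

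An edge is *inner* to a box $b$ if both its ends lie in $b$. Two tours are in the same *$b$-class* if they differ only in edges inner to $b$. Inner edges have length at most $R$, so $\Omega$ is a union of $b$-classes. Let $\mathrm{cut}_b(x)$ be the total length of the edges of $x$ with exactly one end in $b$. Let $\mathrm{tsp}(b)$ be the length of a shortest closed walk through the points of $b$.

**Lemma 3.4.** *Every $b$-class is connected by moves whose four endpoints lie in $b$. The $b$-class of $x$ contains a tour whose inner edges have total length at most $\mathrm{tsp}(b)+|\partial b|+\mathrm{cut}_b(x)$.*

*Proof.* If $x$ has no inner edge, there is nothing to prove. Otherwise, deleting the inner edges leaves disjoint paths with ends in $b$, some of which may be single points. The tours of the class are obtained by arranging and orienting these paths in a cycle.

To pass from one arrangement to another, keep the first path fixed. Bring the next path into position by one reversal, correct its orientation by a second, and continue. Each reversal either exchanges two inner edges or leaves the tour unchanged.

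For the second claim, let $U$ be the set of ends of the paths that are not single points. Every point of $U$ has its own edge leaving $b$. Project $U$ onto $\partial b$ and pair consecutive projections. This gives a perfect matching of $U$ of length at most $\mathrm{cut}_b(x)+|\partial b|$.

Take this matching, a shortest closed walk through the points of $b$, and one link between the two ends of each nontrivial path. Together they form a connected Eulerian multigraph. Follow an Euler tour, listing each nontrivial path when its link is traversed and each single-point path at its first visit. Join consecutive paths of the list directly. The triangle inequality gives the bound. ∎

*Proof of Theorem 3.2.* We bound the length of a tour $x\sim\mu$ in four parts.

*Long edges.* There are $O(n/\ell^2)$ types of scale $\ell$. So the edges of length at least $1/\varepsilon$ have total length at most

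$$\Lambda+2Z(x)+\sum_{\ell\ge1/\varepsilon}O(n/\ell)=\Lambda+2Z(x)+O(\varepsilon n).$$

*Edges between boxes.* Let $\mathrm{cut}(x)$ be their total length. An edge shorter than $1/\varepsilon$ is cut by the grid with probability at most $2\varepsilon$. Averaged over the shift,

$$\mathrm{cut}(x)\le2\varepsilon\,\mathrm{cost}(x)+\Lambda+2Z(x)+O(\varepsilon n).$$

*Crowded boxes.* There are at most $\varepsilon^6n$ of them. Each meets $O(\varepsilon^{-4}/\ell^2)$ types of scale $\ell<1/\varepsilon$. The edges shorter than $\varepsilon$ have total length at most $\varepsilon n$. Apart from long edges, the inner edges of crowded boxes thus have total length at most

$$\varepsilon n+2Z(x)+\varepsilon^6n\sum_{\ell\ge\varepsilon}O(\varepsilon^{-4}/\ell)=2Z(x)+O(\varepsilon n).$$

*Other boxes.* Let $b$ be a box that is not crowded, and let $\mathrm{ex}_b(x)$ be the excess of $x$ over a shortest tour of its $b$-class. A class has at most $D=2^{\beta^2}$ tours, whose lengths differ by at most $B=2\varepsilon^{-2}\beta$. Let $M_b$ be the set of moves whose four endpoints lie in $b$.

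By Lemma 3.4, every tour with $\mathrm{ex}_b\ge1$ has a path of moves from $M_b$, within its class, to a shortest tour of that class. Lemma 2.1(4), with $\gamma=1$ and $s=D$, yields

$$\mathbb E_\mu\,\mathrm{ex}_b\le1+2BDe^{-1/T}+4BD^2e^{B/T}m\,\mathcal E(M_b).$$

The middle term is at most $1$, since $1/T\ge\varepsilon^{-13}$. The sets $M_b$ are disjoint. By Lemma 2.1(2), for every shift,

$$\sum_b\mathbb E_\mu\,\mathrm{ex}_b\le O(\varepsilon n)+C'(\varepsilon,\tau)\,m\sigma .$$

We also have $\sum_b\mathrm{tsp}(b)\le\mathrm{OPT}+\frac32\sum_b|\partial b|$. This is the patching argument of [Kar77], also used in [CM15]: add to the part of an optimal tour inside $b$ the boundary of $b$ and a matching of the crossing points along it. By Lemma 3.4, the inner edges of the boxes that are not crowded have total length at most

$$\mathrm{OPT}+O(\varepsilon n)+2\,\mathrm{cut}(x)+\sum_b\mathrm{ex}_b(x).$$

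*Conclusion.* Add the four parts, average over $x$ and the shift, and apply Lemma 3.3:

$$(1-6\varepsilon)\,\mathbb E\,\mathrm{cost}(X_t)\le\mathrm{OPT}+O(\varepsilon n+\Lambda)+C''(\varepsilon,\tau)\,m\sigma_t .$$

Lemma 2.1(1) gives $\sum_{t<N}\sigma_t\le(2/\tau)(\mathrm{cost}(X_0)+\ln|\Omega|)$. Since $\mathrm{OPT}=O(n)$, averaging over $t$ proves the theorem. ∎

### 3.2 Steiner Tree

Let $P$ be a set of $n$ terminals and $F$ a finite set of candidate Steiner points. For $S\subseteq F$, let $\mathrm{cost}(S)$ be the length of a minimum spanning tree of $P\cup S$. We consider the algorithm of [CM15], with improvement threshold $\varepsilon/n$.

> **Algorithm 2: Local search for Steiner tree**
>
> Start with $S=\emptyset$. While some $S'\subseteq F$ satisfies $|S\triangle S'|\le s$ and $\mathrm{cost}(S')<(1-\varepsilon/n)\,\mathrm{cost}(S)$:
> 1. Set $S=S'$.
> 2. Repeatedly delete points of $S$ that have degree at most two in the minimum spanning tree.

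The initial cost is at most $2\,\mathrm{OPT}$ and step 2 never increases the cost, so there are $O(n/\varepsilon)$ iterations. When Steiner points are unrestricted, take for $F$ a grid of pitch $\varepsilon\,\mathrm{diam}(P)/n$ on the bounding box. This loses a factor $1+O(\varepsilon)$.

**Theorem 3.5.** *For every $\varepsilon>0$ there is $s$ such that, for all $P,F\subset\mathbb R^2$, Algorithm 2 returns a solution of cost at most $(1+O(\varepsilon))\mathrm{OPT}$.*

We use two known results. A *balanced separator* is a vertex set whose removal leaves components with at most $2/3$ of the vertices each.

**Theorem 3.6** (Lee [Lee17]). *An intersection graph of finitely many arcwise connected sets in the plane that has $e$ edges has a balanced separator of size $O(\sqrt e)$.*

**Theorem 3.7** (Frederickson [Fre87]). *Let $a\ge1$ and $0<\eta<1$. Suppose that, for all $j$, every $j$-vertex subgraph of $\Gamma$ has a balanced separator of size at most $a\sqrt j$. Then $\Gamma$ is a union of edge-disjoint subgraphs, called regions, with $(2a/\eta)^{O(1)}$ vertices each and the following property. Call a vertex a boundary vertex if it lies in several regions. The numbers of boundary vertices of the regions sum to at most $\eta|V(\Gamma)|$.*

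Frederickson states this for planar graphs, and his proof uses only the separators. There are at most $2|V(\Gamma)|$ nonempty regions.

**Items.** Let $S$ be the output and put $\gamma=\varepsilon\,\mathrm{cost}(S)/n$. We first cut the tree into small parts, by the method of Borchers and Du [BD97].

Root the tree at a terminal. From each $v\in S$, go to its second child and then follow first children until a terminal is reached. These paths are edge-disjoint, so $\sum_{v\in S}d(v,P)\le\mathrm{cost}(S)$. Group $S$ by depth modulo $1/\varepsilon$. Some group $S_0$ has $\sum_{v\in S_0}d(v,P)\le\varepsilon\,\mathrm{cost}(S)$. From now on, the terminals are the points of $P'=P\cup S_0$.

Split the tree at $P'$ into a family $\mathcal L$ of at most $2n$ subtrees. Degrees in a Euclidean minimum spanning tree are at most six, so each subtree has at most $\kappa=6^{1+1/\varepsilon}$ vertices.

The theorem of [BD97] states that, in any metric, trees with at most $\kappa$ terminals each can connect all terminals at total length at most $1+1/\lfloor\log_2\kappa\rfloor$ times the optimum. This gives a family $\mathcal G$ that connects $P'$, with at most $\kappa$ terminals and $\kappa$ Steiner points per tree, and

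$$\mathrm{len}(\mathcal G)\le(1+\varepsilon)\,(\mathrm{OPT}+\varepsilon\,\mathrm{cost}(S)).$$

We call the members of $\mathcal L$ and $\mathcal G$ *items*, and regard them as joined only at terminals.

Let $A\subseteq\mathcal L$ and $B\subseteq\mathcal G$ with $|A|+|B|\le s/\kappa$. Let $E$ be a set of segments between terminals such that $(\mathcal L\setminus A)\cup B\cup E$ connects $P'$. The algorithm may replace the Steiner points of $A$ by those of $B$. Since it has stopped,

$$\mathrm{len}(A)\le\mathrm{len}(B)+\mathrm{len}(E)+\gamma. \tag{1}$$

We compare the two families one range of lengths at a time. Let $K=e^{\kappa/\varepsilon}$, and let $N(t)$ be the number of items longer than $t$.

**Lemma 3.8.** *Let $t>0$ and $t'=Kt$. Let $\mathcal L_t$ and $\mathcal G_t$ be the items of length in $(t,t']$. If $s$ is large enough in terms of $\varepsilon$, then*

$$\mathrm{len}(\mathcal L_t)\le\mathrm{len}(\mathcal G_t)+O(\kappa)\big(tN(t)+t'N(t')\big)+\gamma|\mathcal L_t| .$$

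*Proof.* Call a segment between terminals *short* if its length is at most $t$. The connected components of $P'$ under short segments are the *clusters*. Distinct clusters are more than $t$ apart, so $O(K^2)$ of them meet any disk of radius $3t'$. A cluster may have large diameter.

*Thinning.* Scan $\mathcal L_t$ in any order. Keep an item if it joins two clusters not yet connected by the items kept before it. Do the same, separately, for $\mathcal G_t$.

Deleting a discarded item of $\mathcal L_t$ from $\mathcal L$ leaves at most $\kappa$ components, and short segments can reconnect them. By (1), that item has length at most $\kappa t+\gamma$.

Within each family, the number of kept items contained in a disk is at most the number of clusters meeting that disk.

*Division.* Let $\Gamma$ be the incidence graph between the kept items and the clusters containing their terminals. It has at most $(\kappa+1)N(t)$ vertices.

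Draw each item as its tree, and each cluster as its subtree in a minimum spanning tree of $P'$. The drawings of the clusters are disjoint. Each item meets $O(K^2)$ clusters and kept items. So any $j$ of the drawings have $O(K^2j)$ intersecting pairs. By Theorem 3.6, every $j$-vertex subgraph of $\Gamma$ has a balanced separator of size $O(K\sqrt j)$. Apply Theorem 3.7 with $\eta=1/K$. The regions have size $K^{O(1)}$, and we take $s$ to be $\kappa$ times this size.

*Exchange.* Fix a region. Let $A$ be its non-boundary items from $\mathcal L$, and let $B$ be all its items from $\mathcal G$. Assume $A\neq\emptyset$. An *anchor* of the region is a boundary vertex, or a non-boundary cluster containing a terminal of an item of $\mathcal G$ longer than $t'$. Let $\alpha$ be the number of anchors.

The short segments, the kept items of $\mathcal G_t$ and the items of $\mathcal G$ longer than $t'$ together connect $P'$. Consider the subgraph of the region formed by its clusters and $B$. A component of it that has no anchor is closed under all these connections, so it contains every cluster. Hence this subgraph has at most $\max\{1,\alpha\}$ components that contain clusters.

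Every component of $\mathcal L\setminus A$ contains a terminal of an item of $A$, and the cluster of that terminal is in the region. Thus $(\mathcal L\setminus A)\cup B$ and the short segments form at most $\max\{1,\alpha\}$ components. Segments between terminals of a common item of $A$ restore connectivity. At most $\alpha$ of these are needed, each of length at most $t'$.

Since $\mathcal L\setminus A$ has at most $\kappa|A|$ components, we then need only $\kappa|A|$ of the short segments. By (1),

$$\mathrm{len}(A)\le\mathrm{len}(B)+\alpha t'+\kappa|A|t+\gamma .$$

*Summation.* The regions have at most $(\kappa+1)N(t)/K$ boundary vertices, counted with multiplicity, and at most $\kappa N(t')$ other anchors. Boundary items of $\mathcal L$ are missing from the sum, and boundary items of $\mathcal G$ are repeated in it. Each such occurrence costs at most $t'=Kt$. Summing over the regions and the discarded items proves the lemma. ∎

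*Proof of Theorem 3.5.* Let $t_j=K^{j+\xi}$ for $j\in\mathbb Z$, with $\xi$ uniform in $[0,1)$. For an item of length $\ell$, the expectation of $\sum_{t_j<\ell}t_j$ is $\ell/\ln K$. So for some $\xi$,

$$\sum_jt_jN(t_j)\le\frac\varepsilon\kappa\,\big(\mathrm{cost}(S)+\mathrm{len}(\mathcal G)\big).$$

Summing Lemma 3.8 over the $t_j$ gives

$$\mathrm{cost}(S)\le\mathrm{len}(\mathcal G)+O(\varepsilon)\big(\mathrm{cost}(S)+\mathrm{len}(\mathcal G)\big)+2n\gamma .$$

The theorem follows from the value of $\gamma$ and the bound on $\mathrm{len}(\mathcal G)$. ∎

## 4 Clustering Problems

Let $n=|\mathcal C|+|F|$. By Corollary 2.2, it suffices to show that stable solutions are good.

The following proposition is essentially the exchange argument of [CKM19], combined with a balancing step like that of [CM15]. We prove it because we need its error term to ignore common centers.

**Proposition 4.1.** *For $0<\eta\le1/2$ there is $r=\eta^{-O(1)}$ with the following property. Let $L,G\subseteq F$ be nonempty, and put $\delta=|L\triangle G|$. There are at most $2\delta$ sets $L_i$, with $L\cap G\subseteq L_i\subseteq L\cup G$ and $|L\triangle L_i|\le r$, such that*

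- *(a) $d(z,L_i)\le\max\{d(z,L),d(z,G)\}$ for every point $z$;*
- *(b) $\sum_i(\mathrm{serv}(L_i)-\mathrm{serv}(L))\le\mathrm{serv}(G)-\mathrm{serv}(L)$;*
- *(c) $\sum_i(|L_i|-|L|)\le|G|-|L|+\eta\delta$.*

*If $|G|\le|L|-2\eta\delta$, we may also require $|L_i|\le|L|$ for all $i$.*

*Proof.* A Delaunay triangulation of $L\cup G$ is planar, and the centers in any closed disk induce a connected subgraph of it. Delete the vertices of $L\cap G$ and apply Theorem 3.7. For each region, form $L_i$ from $L$ by removing the non-boundary vertices of the region that lie in $L$ and adding its vertices that lie in $G$. Counting gives (c).

For (a), the disk around $z$ of radius $\max\{d(z,L),d(z,G)\}$ contains a Delaunay path from a center of $L$ to a center of $G$. Consider the first vertex of this path that was not removed. Either it belongs to $L$, or it is a vertex of $G\setminus L$ adjacent to a removed vertex and hence in the same region. In both cases it lies in $L_i$.

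For (b), consider a client $c$. If $d(c,G)<d(c,L)$, then no $L_i$ increases its distance, by (a), and some $L_i$ contains its nearest center in $G$. Otherwise, at most one $L_i$ lacks its nearest center in $L$, and there its distance is at most $d(c,G)$. Summing over the clients gives (b).

These arguments remain valid if we group the regions and perform all the changes of a group together. Let $r_0$ bound the size of a region. If $|G|\le|L|-2\eta\delta$, the changes in cardinality lie in $[-r_0,r_0]$ and have mean at most $-\eta/2$. Order the regions greedily so that the partial sums of their deviations from the mean stay in $[-2r_0,2r_0]$. Every block of at least $b=\lceil8r_0/\eta\rceil$ consecutive regions then has nonpositive total change. Use blocks of between $b$ and $2b$ regions, or a single block if there are fewer than $b$. ∎

### 4.1 Facility Location

**Theorem 4.2.** *Run Algorithm 1 from $X_0=F$, with $T_0=f$ and the halving schedule. With $n^{1/\varepsilon^{O(1)}}$ steps, it returns a solution of cost at most $(1+O(\varepsilon))\mathrm{OPT}$ with probability at least $1-1/n$.*

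*Proof.* Take $\eta=\varepsilon$ in Proposition 4.1. By Corollary 2.2, the algorithm visits an $(r,\varepsilon f,rf)$-stable solution $L$. Let $G$ be optimal.

Go from $L$ to $L_i$ by first opening the new centers and then closing the old ones. Every intermediate solution contains $L$ or $L_i$, together with at most $r$ other centers. Stability therefore forces $\mathrm{cost}(L_i)>\mathrm{cost}(L)-\varepsilon f$. By (b) and (c),

$$\mathrm{cost}(L)\le\mathrm{cost}(G)+3\varepsilon f\delta .$$

Finally, $f\delta\le\mathrm{cost}(L)+\mathrm{cost}(G)$. ∎

### 4.2 $k$-Median and $k$-Means

The cardinality constraint creates two difficulties. We can no longer open centers before closing others. Moreover, a temperature high enough to rearrange a few expensive clusters may leave the centers of many cheap clusters slightly displaced.

We handle the first by borrowing centers from elsewhere, and the second by *re-centering*. To re-center a solution, assign each client to its nearest center, and replace each center by the best candidate for its cluster. This is one step of Lloyd's method.

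**Theorem 4.3.** *Run Algorithm 1 from any solution of cost at most $n^{O(1)}\mathrm{OPT}$, with $T_0=\mathrm{cost}(X_0)$ and the halving schedule. With $n^{1/\varepsilon^{O(1)}}$ steps, and with probability at least $1-1/n$, it visits a solution whose re-centering costs at most $(1+O(\varepsilon))\mathrm{OPT}$.*

A suitable start is a farthest-point traversal of the clients, moved to the nearest candidates. Returning the best re-centering of a visited solution then gives an approximation scheme.

*Proof.* Assume $k\ge2$ and $\mathrm{OPT}>0$, and let $O$ be an optimal solution. For $o\in O$, let $C_o$ be its cluster and $\Delta_o$ its distance to the nearest other center of $O$.

**The temperature.** Sort the numbers $|C_o|\Delta_o^p$ as $\omega_1\le\dots\le\omega_k$. Let $v$ be the largest index with $v\omega_v\le\varepsilon^2\mathrm{OPT}$, or $v=0$ if there is none. Put

$$\lambda=\frac{\varepsilon^2\mathrm{OPT}}{v+1},\qquad\gamma=\varepsilon^4\lambda .$$

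Every center after the first $v$ has $|C_o|\Delta_o^p>\lambda$. The number $\gamma$ depends only on the instance and lies between $\varepsilon^6\mathrm{OPT}/(k+1)$ and $\mathrm{OPT}$. By Corollary 2.2, it suffices to consider an $(s,\gamma,K\gamma)$-stable solution $L$, for sufficiently large $s,K=\varepsilon^{-O(1)}$.

The graph that joins each center of $O$ to one nearest other center is 3-colorable. So we can delete at least $v/3$ of the first $v$ centers while keeping their nearest neighbors. Call the result $O^-$. Since $(d+\Delta)^p\le(1+\varepsilon)d^p+2\Delta^p/\varepsilon$, we have $\mathrm{cost}(O^-)\le(1+3\varepsilon)\mathrm{OPT}$.

**Matched centers.** Call $o$ *rigid* if it is not among the first $v$ centers and its cluster costs at most $\varepsilon^2\lambda/4$ in $O$. All but $O((v+1)/\varepsilon^4)$ centers are rigid.

The open balls $B(o,\Delta_o/2)$ are disjoint. A rigid center $o$ is *matched* if its ball contains exactly one center $o'$ of $L$ and $d(o,o')\le\varepsilon\Delta_o$. We call $o'$ its *partner*. Let $u$ be the number of unmatched centers of $O$. Let $H$ and $G$ be obtained from $O$ and $O^-$, respectively, by replacing every matched center by its partner.

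A client is a *core client* if it lies within $\Delta_o/8$ of a matched center $o$. Such a client is served by $o$ in $O$ and $O^-$. It is served by $o'$ in every subset of $L\cup H$ that contains all partners. All the swaps below stay among these subsets, so they do not affect core clients.

For any other client $c$ and any matched center $o$,

$$|d(c,o')-d(c,o)|\le8\varepsilon\,d(c,o). \tag{2}$$

Write $\mathrm{cost}^\circ$ for the cost of the non-core clients. By (2), both $\mathrm{cost}^\circ(H)$ and $\mathrm{cost}^\circ(G)$ are $O(\mathrm{OPT})$. We write $c_S=d(c,S)$.

**Step 1: few centers are unmatched.** We use the single-swap argument of [AGK+04, GT08]. For $g\in H$, let $\nu(g)$ be a nearest center of $L$. A client served by $g$ in $H$ is within $2c_H+c_L$ of $\nu(g)$.

We assign to each $g\in H\setminus L$ a center $l(g)\in L\setminus H$. If $\nu(g)\in L\setminus H$ and $g$ is its only preimage, set $l(g)=\nu(g)$. Equally many centers then remain on the two sides. At least half of those remaining in $L\setminus H$ have no preimage, and we assign these, each at most twice. Thus $l(g)\neq\nu(g')$ whenever $g'\ne g$.

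When $g$ replaces $l(g)$, send to $g$ the clients it serves in $H$. Send every other client of $l(g)$ to $\nu(g')$, where $g'$ serves it in $H$. By stability, each of these at most $u$ swaps gains less than $\gamma$. Clients whose center in $H$ lies in $L$ have $c_H\ge c_L$. Summing over the swaps therefore gives

$$-\gamma u\le\sum_{c\text{ non-core}}\Big(c_H^p-c_L^p+2\big((2c_H+c_L)^p-c_L^p\big)\Big).$$

Since $(2c_H+c_L)^p-c_L^p\le20c_H^p+c_L^p/4$, we obtain $\mathrm{cost}^\circ(L)=O(\mathrm{OPT}+\gamma u)$.

Call a rigid center $o$ *deserted* if $d(o,L)>\varepsilon\Delta_o$. Each client of $C_o$ is then non-core and satisfies $\varepsilon^p\Delta_o^p\le2(c_O^p+c_L^p)$. So these clients pay at least $\varepsilon^2\lambda/4$ in $L$.

An unmatched center that is rigid and not deserted has two non-partner centers of $L$ in its ball. There are $u$ non-partner centers in all. Hence at least $u/2$ centers of $O$ are non-rigid or deserted, and

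$$u=O\Big(\frac{v+1}{\varepsilon^4}+\frac{\mathrm{OPT}+\gamma u}{\varepsilon^2\lambda}\Big)=O\Big(\frac{v+1}{\varepsilon^4}\Big)+O(\varepsilon^2u).$$

We conclude that

$$u=O((v+1)/\varepsilon^4),\qquad\gamma u=O(\varepsilon^2\mathrm{OPT}),\qquad\mathrm{cost}^\circ(L)=O(\mathrm{OPT}). \tag{3}$$

**Step 2: $L$ is nearly as good as $H$ or $G$.** We have $|L\triangle G|\le2u$ and $|G|\le k-v/3$. By (3), for a suitable $\eta=\Theta(\varepsilon^4)$, the last clause of Proposition 4.1 applies whenever $v\ge1$. Let $r$ be the corresponding size bound.

*Case $v<6r$.* We go from $L$ to $H$ in at most $u\le s$ swaps, keeping $\nu(g)$ open as long as $g\in H$ is missing. This is possible because, at each stage, there are as many missing centers of $H$ as open centers outside $H$. One of the latter therefore equals $\nu(g)$ for at most one missing $g$. Swap it for that $g$, or for any missing center if there is no such $g$.

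Throughout, each client is within $2c_H+c_L$ of an open center. By (3), the cost rises by at most $O(\mathrm{OPT})=O(r\varepsilon^{-6}\gamma)\le K\gamma$. Stability gives $\mathrm{cost}(L)\le\mathrm{cost}(H)+\gamma$.

*Case $v\ge6r$.* Take the sets $L_i$ of Proposition 4.1, and put back removed centers until $|L_i|=k$. Suppose that $\mathrm{cost}(L_i)\le\mathrm{cost}(L)-\gamma$ for some $i$.

For $g\in G$, choose a nearest center $\nu(g)$ of $L$, preferring one that lies in $L_i$. Let $W=(L\cap L_i)\setminus\nu(G)$. Then $|W|\ge v/3-r\ge v/6\ge r$, and $W$ contains no partner.

Both $L\setminus W$ and $L_i\setminus W$ contain a center within $d(g,L)$ of each $g\in G$. For the first set, this center is $\nu(g)$. For the second, if $\nu(g)\notin L_i$, then (a) supplies such a center, and our preference ensures that it lies in $L_i\setminus L$.

So closing any part of $W$, in $L$ or in $L_i$, leaves each affected client within $2c_G+c_L$ of a center. By (3), the $p$th powers of these distances sum to $O(\mathrm{OPT})$ over the non-core clients. By averaging, there is $W'\subseteq W$ of size $|L\setminus L_i|$ whose removal from $L$ and from $L_i$ costs at most

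$$O(r\,\mathrm{OPT}/v)=O(r\varepsilon^{-6}\gamma)\le K\gamma .$$

Now swap the centers of $W'$ for those of $L_i\setminus L$, one at a time. Then swap the centers of $L\setminus L_i$ for those of $W'$. These at most $2r\le s$ swaps lead to $L_i$, and every intermediate solution contains $L\setminus W'$ or $L_i\setminus W'$. This contradicts stability.

Hence every $L_i$ gains less than $\gamma$. By (b), $\mathrm{cost}(L)\le\mathrm{cost}(G)+4u\gamma$.

**Step 3: re-centering.** Core clients pay the same in $L$, $H$ and $G$. By Step 2, (2) and (3), there is $O^*\in\{O,O^-\}$ such that

$$\mathrm{cost}^\circ(L)\le(1+O(\varepsilon))\,\mathrm{cost}^\circ(O^*)+O(\varepsilon\,\mathrm{OPT}).$$

Keep the clusters of $L$ and move each partner $o'$ to $o$. Core clients now pay what they pay in $O^*$. By (2), the others pay at most $(1+O(\varepsilon))\,\mathrm{cost}^\circ(L)$. The total is at most $(1+O(\varepsilon))\mathrm{OPT}$, and re-centering does at least as well. ∎

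**Other Metrics and Limitations.** Section 4 uses the plane only through the Delaunay triangulation. In a weighted graph excluding a fixed minor, contract the Voronoi cells instead, as in [CKM19]. The resulting graph has square-root separators [AST90]. The centers in a ball around $z$ induce a connected subgraph of it, because a shortest path from $z$ to a center enters only cells of centers at least as close to $z$. So Theorems 4.2 and 4.3 also hold in these graphs.

Our constants are large. The constant $C$ in Theorem 3.1 is exponential in a power of $1/\varepsilon$, and $s$ in Theorem 3.5 is doubly exponential in $1/\varepsilon$. For TSP on worst-case inputs we prove only an additive guarantee. We leave open whether annealing with one Steiner point per move is an approximation scheme on worst-case inputs.

## Appendix A: Polynomial-Time Annealing Algorithms

*Proof of Lemma 2.1.* Part 2 is a variant of an inequality of Miclo [Mic97], and part 4 uses canonical paths [JS89].

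Fix a step, with transition matrix $P$, and let $\mu'=\mu P$. For neighbors $x$ and $y$,

$$\pi(x)P(x,y)=\pi(y)P(y,x)=q\min\{\pi(x),\pi(y)\}.$$

Consider the probability distributions $J(x,y)=\mu(x)P(x,y)$ and $J'(x,y)=\mu'(y)P(y,x)$. Wherever $J>0$,

$$\ln\frac{J(x,y)}{J'(x,y)}=\ln\frac{\mu(x)}{\pi(x)}-\ln\frac{\mu'(y)}{\pi(y)}.$$

Taking the expectation under $J$ gives $\sigma=\mathrm{KL}(J\|J')\ge0$.

*Part 1.* Let $\mathrm H$ denote entropy, and define the free energy

$$\Phi_t=\mathbb E\,\mathrm{cost}(X_t)+T_t\big(\ln|\Omega|-\mathrm H(\mu_t)\big).$$

Expanding the definition of $\sigma_t$ and using $T_{t+1}\le T_t$ gives $T_t\sigma_t\le\Phi_t-\Phi_{t+1}$. Moreover,

$$\mathrm{OPT}\le\mathbb E\,\mathrm{cost}(X_t)\le\Phi_t\le\mathbb E\,\mathrm{cost}(X_t)+T_t\ln|\Omega| .$$

Both claims follow.

*Part 2.* Let $h'=\sqrt{\mu'/\pi}$. Relative entropy dominates squared Hellinger distance, so

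$$\sigma\ge\sum_{x,y}\Big(\sqrt{J(x,y)}-\sqrt{J'(x,y)}\Big)^2=\sum_{x,y}\pi(x)P(x,y)\,(h(x)-h'(y))^2 .$$

Since $P(y,y)\ge1/2$, the diagonal terms give $\sum_y\pi(y)(h(y)-h'(y))^2\le2\sigma$. Now sum the inequality

$$(h(x)-h(y))^2\le2(h(x)-h'(y))^2+2(h'(y)-h(y))^2$$

with weights $\pi(x)P(x,y)$. The result is at most $2\sigma+4\sigma$.

*Part 3.* For any function $\varphi$, the variational formula for relative entropy gives

$$\mathbb E_J\varphi\le\sigma+\ln\mathbb E_{J'}e^\varphi\le\sigma+\mathbb E_{J'}(e^\varphi-1).$$

Take $\varphi=wg/2T$ on moves and $\varphi=0$ elsewhere. By convexity, $e^\varphi-1\le we^{g/2T}$. On moves of positive gain, $J(x,y)=q\mu(x)$ and $J'(x,y)=q\mu'(y)e^{-g/T}$. Substituting gives the claim.

*Part 4.* Let $x=x_0,\dots,x_j$ be the path of $x\in A$. By the Cauchy–Schwarz inequality,

$$\mu(x)=\pi(x)h(x)^2\le2\pi(x)h(x_j)^2+2s\,\pi(x)\sum_{i<j}(h(x_i)-h(x_{i+1}))^2 .$$

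The first term is at most $2e^{-\gamma/T}\mu(x_j)$. In the second, $\pi(x)\le e^{B/T}\min\{\pi(x_i),\pi(x_{i+1})\}$. When we sum over $x\in A$, every solution and every move occurs at most $D$ times, which gives the bound. ∎
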